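\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\fg}{{\mathfrak G}}
\newcommand{\fs}{{\mathfrak S}}

\numberwithin{equation}{section}
\newtheorem{conj}[equation]{Conjecture}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[equation]{Remarks}

\begin{document}
\title[The nonnegativity conjectures in the quadratic algebra]{The Failure of the Nonnegativity Conjectures in the Fomin-Kirillov Quadratic Algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We disprove the nonnegativity conjecture of Fomin and Kirillov, and with it the $K$-theoretic version due to Lenart and Yong, for every $n\ge 8$. The smallest of our counterexamples is the Schur polynomial $s_{(4,4)}$ evaluated at three Dunkl elements. We also show that the cohomological conjecture holds for all Grassmannian permutations in $S_n$ precisely when $n\le 7$, and that a Schur polynomial of shape $(\lambda_1,\lambda_2)$ in $k$ Dunkl elements is nonnegative for all $n$ precisely when $k\le 2$ or $\lambda_2\le 3$.
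\end{abstract}

\maketitle

\section{Introduction}

The structure constants $c_{uv}^w$ for the Schubert basis of the cohomology of the flag variety $Fl_n$ are nonnegative for geometric reasons, but no combinatorial rule for them is known in general. Fomin and Kirillov \cite{FK} conjectured that this positivity is already present in a certain noncommutative algebra, and Lenart \cite{Len} carried their program over to $K$-theory. In this paper, we show that the conjectured positivity fails in both settings.

The {\em quadratic algebra} $\cE_n$ is the graded ring with generators $[ij]=-[ji]$ of degree one, for $1\le i\ne j\le n$, and relations
\[[ij]^2=0\,,\qquad [ij][jk]+[jk][ki]+[ki][ij]=0\,,\qquad [ij][kl]=[kl][ij]\,,\]
where $i,j,k,l$ are distinct. By a {\em monomial} we mean a product of generators $[ij]$ with $i<j$, and $\cE_n^+$ denotes the cone of nonnegative combinations of monomials. Our negative results hold even if real coefficients are allowed, while our positive results give integer coefficients.

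The {\em Dunkl elements} $\theta_p:=\sum_{i\ne p}[pi]$ commute, and the symmetric polynomials without constant term vanish at $\theta_1,\ldots,\theta_n$ \cite{FK}. Let $t_{ij}$ be the transposition of $i,j$, and let $l(w)$ be the length of $w$. In the {\em Bruhat representation} on the group algebra of $S_n$, the generator $[ij]$ with $i<j$ sends $w$ to $wt_{ij}$ if $l(wt_{ij})=l(w)+1$, and to $0$ otherwise. The Schubert polynomial $\fs_u$, evaluated at the Dunkl elements, then sends $v$ to $\sum_w c_{uv}^w\,w$. So an expression for $\fs_u(\theta)$ without negative terms gives a positive rule for all $c_{uv}^w$.

\begin{conj}\cite[Conjecture 8.1]{FK}\label{conjH}
We have $\fs_w(\theta)\in\cE_n^+$ for every $w$ in $S_n$.
\end{conj}

In $K$-theory, one uses the Grothendieck polynomials $\fg_w$ and the elements
\[\kappa_p:=1-(1+[p-1,p])\cdots(1+[1p])\,(1+[np])\cdots(1+[p+1,p])\,.\]
The main theorem of \cite{Len} is that the $\kappa_p$ commute, so that $\fg_w(\kappa)$ is defined. Kirillov and Maeno \cite{KM} reproved this using the Yang-Baxter equation, and showed that the $\kappa_p$ generate a copy of $K^0(Fl_n)$. This left open the following conjecture of \cite{Len}, which is credited there to A.~Yong and is restated in \cite{KM}.

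\begin{conj}\cite[Conjecture 3.2]{Len}\label{conjK}
For every $w$ in $S_n$ and every $d$, the degree $d$ component of $(-1)^{d-l(w)}\fg_w(\kappa)$ lies in $\cE_n^+$.
\end{conj}

The Schubert polynomials of the Grassmannian permutations in $S_n$ are the Schur polynomials $s_\lambda(x_1,\ldots,x_k)$, where $\lambda$ fits in a rectangle with $k$ rows and $n-k$ columns. Postnikov settled the case of one row or one column. Given $k$, let us call the indices $i\le k$ {\em left}, and the indices $j>k$ {\em right}.

\begin{thm}\cite{Pos}, see also \cite[Section 2]{MPP}.\label{pieri}
We have
\[h_r:=h_r(\theta_1,\ldots,\theta_k)=\sum\,[i_1j_1]\cdots[i_rj_r]\,,\]
summed over left indices $i_1\le\ldots\le i_r$ and distinct right indices $j_1,\ldots,j_r$. The element $e_r(\theta_1,\ldots,\theta_k)$ is the analogous sum with $i_1,\ldots,i_r$ distinct and $j_1\le\ldots\le j_r$.
\end{thm}

M\'esz\'aros, Panova, and Postnikov \cite{MPP} proved Conjecture \ref{conjH} for hooks, for hooks with a box added in position $(2,2)$, and for rectangles of full width or height. As the next case, they proposed to treat two-row shapes by means of the Jacobi-Trudi identity
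\begin{equation}\label{JT}
s_{(\lambda_1,\lambda_2)}=h_{\lambda_1}h_{\lambda_2}-h_{\lambda_1+1}h_{\lambda_2-1}\,.
\end{equation}
Yu \cite{Yu} recently found a positive rule for the corresponding structure constants, working with chains in the Bruhat order rather than in $\cE_n$.

In Section 2, we prove that $s_{(\lambda_1,\lambda_2)}(\theta_1,\ldots,\theta_k)$ is not in $\cE_n^+$ when $k\ge3$, $\lambda_2\ge 4$, and $n$ is large enough. In Section 3, we prove that it is in $\cE_n^+$ when $k\le2$ or $\lambda_2\le3$. In Section 4, we deduce that Conjectures \ref{conjH} and \ref{conjK} are false for all $n\ge 8$, and that the Grassmannian case of Conjecture \ref{conjH} is true for $n\le 7$; we also give large families of further counterexamples. No computer calculation is used.

\section{The counterexamples}

\begin{thm}\label{neg}
Let $\lambda=(\lambda_1,\lambda_2)$ with $\lambda_1\ge\lambda_2\ge4$. If $k\ge 3$ and $n-k\ge\lambda_1+\lambda_2-3$, then $s_\lambda(\theta_1,\ldots,\theta_k)$ does not lie in $\cE_n^+$.
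\end{thm}

For $S\subseteq[n]:=\{1,\ldots,n\}$, let $\cE_S$ be the quadratic algebra on the ordered index set $S$, with Dunkl elements $\theta_i^S$. There is a homomorphism $\cE_n\to\cE_S$ which kills the generators having an index outside $S$. It preserves the cones, and sends $\theta_i$ to $\theta_i^S$ if $i\in S$, and to $0$ otherwise. Hence we may assume, for the rest of this section, that
\[k=3\,,\qquad n=\lambda_1+\lambda_2\,.\]

The idea is to find five matrix coefficients in a representation of $\cE_n$ which all equal $1$ on $s_\lambda$, although any nonnegative expansion would force the sum of three of them to be at most the sum of the other two. We use the {\em extended Bruhat representation} of S.~J.~Lee \cite{Lee}, which is defined for $i<j$ by
\[[ij]\,w:=\begin{cases}wt_{ij}&\text{if $w(i)<w(j)$}\,,\\ 0&\text{otherwise}\,.\end{cases}\]
To see that this is a representation, only the three-term relations need checking. For $i<j<m$, they read $[ij][jm]=[jm][im]+[im][ij]$ and $[jm][ij]=[im][jm]+[ij][im]$. Both sides of the first one turn the entries $(x,y,z)$ in positions $i,j,m$ into $(z,x,y)$ if $z$ is the largest, and give $0$ otherwise. Both sides of the second one turn them into $(y,z,x)$ if $x$ is the smallest, and give $0$ otherwise.

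Given $u,v$ in $S_n$, a {\em filling} is an injective map $z$ from the right indices to $[n]$ such that $v(j)\le z(j)\le u(j)$. We draw a {\em first arrow} $z(j)\to u(j)$ whenever $z(j)<u(j)$, and a {\em second arrow} $v(j)\to z(j)$ whenever $v(j)<z(j)$. The {\em route} of a left index $i$ starts at $u(i)$, follows first arrows as long as possible, and then follows second arrows as long as possible. The filling is {\em admissible} if the route of each left index $i$ ends at $v(i)$. The next lemma parallels the description of pairs of chains in \cite{Yu}; see also \cite{FGX} for the Pieri rule in the extended setting.

\begin{lem}\label{fill}
The coefficient of $v$ in $h_sh_r\,u$ is the number of admissible fillings with $r$ first arrows and $s$ second arrows.
\end{lem}

\begin{proof}
Suppose that a term of $h_r$ in Theorem \ref{pieri} sends $u$ to $w$. Each left position is exchanged in turn with some right positions, receiving a larger entry each time, and no right position is used twice. Thus the restriction $z$ of $w$ to the right indices satisfies $z(j)\le u(j)$, and $w(i)$ is reached from $u(i)$ by following the $r$ first arrows as long as possible. In particular, $z$ determines the term.

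Conversely, let $z$ be injective with $z(j)\le u(j)$. Its first arrows form disjoint increasing paths. By injectivity, the start of such a path is not of the form $u(j)$ with $j$ right, so it is $u(i)$ for a left index $i$. Hence $z$ comes from a term. Now apply the same description to the passage from $w$ to $v$.
\end{proof}

In particular, the coefficient of $v$ in $s_\lambda\,u$ vanishes if $u(j)<v(j)$ for some right $j$. Moreover, it does not change if the left positions, or the right positions, are permuted in the same way in $u$ and $v$.

We now choose the matrix coefficients. Let $p:=\lambda_1-3$ and $q:=\lambda_2-4$, so that $p>q\ge0$. Take $n$ symbols, called {\em cards}: five single cards $a,b,c,A,B$, and two {\em blocks} $g=\{g_0,\ldots,g_p\}$ and $C=\{C_0,\ldots,C_q\}$. Define two bijections $u_0,v_0$ from $[n]$ to the cards by
\[\begin{array}{c|ccc|cccc|cc}
\text{position}&1&2&3&4&5&6&7&\multicolumn{2}{c}{8,\ldots,n}\\ \hline
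u_0&c&a&b&g_0&C_0&A&B&g_1\ \ldots\ g_p&C_1\ \ldots\ C_q\\
v_0&C_q&B&A&c&g_p&a&b&g_0\ \ldots\ g_{p-1}&C_0\ \ldots\ C_{q-1}
\end{array}\]
The permutation $f:=v_0u_0^{-1}$ of the cards has two cycles:
\begin{equation}\label{cycles}
f=(c,C_q,\ldots,C_0,g_p,\ldots,g_0)\,(a,B,b,A)\,.
\end{equation}
A total order on the cards is a bijection $\omega$ from the cards to $[n]$. We set
\[\gamma(\omega):=\langle\text{coefficient of $\omega v_0$ in $s_\lambda(\theta_1,\theta_2,\theta_3)\,\omega u_0$}\rangle\,,\]
and we call $\omega$ {\em null} if $\gamma(\omega)=0$. By the observation above, $\omega$ is null if $g_i<g_{i-1}$ or $C_i<C_{i-1}$ for some $i$.

We are mostly concerned with orders in which each block is an interval, ordered by its subscripts, and in which $a<A$, $b<B$, and $c<g<C$. Such an order is written as a {\em word} in the seven letters $a,b,c,g,A,B,C$, listed increasingly. There are two involutions on words. The first, $\sigma$, substitutes $a\leftrightarrow b$ and $A\leftrightarrow B$. The second, $\rho$, reverses the word and substitutes $a\leftrightarrow B$, $b\leftrightarrow A$, and $c\leftrightarrow C$. We write $\chi(\cdot)$ for the truth value, $0$ or $1$, of a statement.

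\begin{lem}\label{values}
For every word $\omega$, we have $\gamma(\rho\omega)=\gamma(\omega)$. If $A,B,C$ are the last three letters of $\omega$, in any order, then $\gamma(\omega)=\psi(\omega)+\psi(\sigma\omega)$, where
\[\psi:=\chi(c<a<g)\,\bigl(\chi(A<B<C)+\chi(b<a)\,\chi(A<C)+\chi(B<C<A)\bigr)\,.\]
\end{lem}

\begin{proof}
We identify the cards with their ranks in $\omega$.

\underline{Step 1: Collapsing the blocks.} In a filling, call a right index $j$ {\em low} if $z(j)=v(j)$, {\em high} if $z(j)=u(j)$, and {\em interior} otherwise. The fillings contributing to (\ref{JT}) have $n$ arrows. As there are $n-3$ right indices, exactly three of them are interior. Give such a filling the weight $X^{\#\mathrm{low}}\,Y^{\#\mathrm{high}}$, and let $F$ be the total weight of the admissible ones. By Lemma \ref{fill}, $\gamma(\omega)$ is the coefficient of $X^{q+1}Y^p$ in $F$ minus the coefficient of $X^qY^{p+1}$.

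The indices $j\ge8$ are never interior. By injectivity, among the $p$ indices belonging to the block $g$, the first $i$ are low and the others are high, for some $i$. They occupy all the cards of the block except $g_i$, and they create first arrows $g_0\to\cdots\to g_i$ and second arrows $g_i\to\cdots\to g_p$. The block $C$ behaves in the same way. So collapsing each block to one card respects the routes. It produces an admissible filling of the indices $4,5,6,7$ by the seven letters, for the intervals
\[[c,g]\,,\qquad[g,C]\,,\qquad[a,A]\,,\qquad[b,B]\,,\]
in which exactly one index is not interior. Here admissibility means that the routes starting at $c,a,b$ end at $C,B,A$, respectively.

Conversely, a collapsed filling is lifted by choosing the free card in each block. The choice is arbitrary, except that $z(4)=g$ forces $g_0$, that $z(5)=g$ forces $g_p$, and that $z(5)=C$ forces $C_0$. Put $H_m:=\sum_{i=0}^mX^iY^{m-i}$. The coefficient of $X^iY^{p+q-i}$ in $H_pH_q$ is $\min(i,q)+1$ for $0\le i\le p$, so we obtain the following table.
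\[\begin{array}{l|c|c}
\text{non-interior index}&\text{weight of the lifts}&\text{contribution to $\gamma$}\\ \hline
z(4)=c,\ \ z(6)=a,\ \text{ or }\ z(7)=b&XH_pH_q&1\\
z(4)=g&Y^{p+1}H_q&-1\\
z(5)=g&X^{p+1}H_q&0\\
z(5)=C&Y^{q+1}H_p&0\\
z(6)=A\ \text{ or }\ z(7)=B&YH_pH_q&0
\end{array}\]
In particular, the value of $\gamma$ on a word does not depend on $\lambda$.

\underline{Step 2: Symmetry.} By Step 1, we may take $\lambda=(4,4)$. Let $w_0$ be the longest permutation. The coefficient of $v$ in $[ij]\,u$ equals that of $w_0u$ in $[ij]\,w_0v$. Reversing products is an antiautomorphism of $\cE_n$ which fixes each $\theta_i$, and hence $s_\lambda$. So the coefficient of $v$ in $s_\lambda\,u$ equals that of $w_0u$ in $s_\lambda\,w_0v$. If $(u,v)$ is the pair attached to $\omega$, then $(w_0v,w_0u)$ is the pair attached to $\rho\omega$, up to the exchange of positions $4\leftrightarrow5$ and $6\leftrightarrow7$. Thus $\gamma(\rho\omega)=\gamma(\omega)$.

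\underline{Step 3: The fillings with $z(4)=c$ or $z(4)=g$.} From now on, $A,B,C$ are the last three letters. Note that no second arrow starts at any of them.

If $z(4)=c$, put $x:=g$; the route from $c$ goes at once to $x$. If $z(4)=g$, put $x:=c$; there are second arrows $x\to g\to z(5)$. In both cases, the values $z(5),z(6),z(7)$ lie in $\{x,a,b,A,B,C\}$, and the routes from $x,a,b$ must end at $C,B,A$, using
\begin{align*}
\text{first arrows:}&\quad z(5)\to C\,,\quad z(6)\to A\,,\quad z(7)\to B\,;\\
\text{second arrows:}&\quad x\to z(5)\,,\quad a\to z(6)\,,\quad b\to z(7)\,.
\end{align*}
We list the solutions up to the substitution $\sigma$, which also exchanges the indices $6$ and $7$.

Suppose that $x$ is not a value of $z$. Then the route from $x$ uses only second arrows, so $z(5)\in\{a,b\}$, say $z(5)=a$. For this route to end at $C$, we need either $z(6)=b$ and $z(7)=C$, or $z(6)=C$. In the latter case, the route from $a$ reaches $A$ and has to continue, so $z(7)=A$.

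Suppose instead that $x$ is a value of $z$, say $z(6)=x$. The route from $x$ reaches $A$ and has to continue, so $z(7)=A$ or $z(5)=A$. In the first case it reaches $B$, whence $z(5)=B$. In the second case it reaches $C$, so $C$ is not a value of $z$, and only $z(7)=a$ remains.

In these four solutions all three routes end correctly. The conditions for $5,6,7$ to be interior are as follows.
\[\begin{array}{c|l}
(z(5),z(6),z(7))&\text{conditions}\\ \hline
(a,b,C)&g<a<b,\ \ C<B\\
(a,C,A)&g<a,\ \ C<A<B\\
(B,x,A)&a<x,\ \ A<B<C\\
(A,x,a)&b<a<x,\ \ A<C
\end{array}\]
By Step 1, we must subtract the count for $x=c$ from the count for $x=g$. The first two rows cancel, and the last two give the first two terms of $\psi$.

\underline{Step 4: The fillings with $z(7)=b$ or $z(6)=a$.} These two cases are exchanged by $\sigma$, so let $z(7)=b$. Since $c<z(4)<g$, we have $z(4)=a$. Then $c$ is not a value of $z$, and its route begins with the second arrows $c\to a\to z(6)$, where $z(6)\in\{g,B,C\}$. If $z(6)=g$, the route ends at $z(5)\in\{A,B\}$; if $z(6)=B$, it ends at $B$. Therefore $z(6)=C$. The route from $b$ reaches $B$ and has to continue, so $z(5)=B$. This filling is admissible, and it exists precisely when $c<a<g$ and $B<C<A$. It gives the last term of $\psi$.
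\end{proof}

Next we study individual monomials. Let $M=[i_nj_n]\cdots[i_1j_1]$ be a monomial of degree $n$ such that $u_0t_{i_1j_1}\cdots t_{i_nj_n}=v_0$. Starting from $u_0$, perform these exchanges in order. At the $m$th step, draw an edge from the card in position $i_m$ to the card in position $j_m$, just before they are exchanged. This defines a directed multigraph $\Gamma(M)$ on the cards, with $n$ vertices and $n$ edges. It has two properties which follow from the definitions.
\begin{itemize}
\item We have $M\,\omega u_0=\omega v_0$ if every edge of $\Gamma(M)$ is increasing for $\omega$, and $M\,\omega u_0=0$ otherwise. In the first case, we say that $M$ is {\em compatible} with $\omega$.
\item The product of the edges, viewed as transpositions of cards and applied in order, is $f$. In particular, each cycle of $f$ lies in one connected component.
\end{itemize}

\begin{lem}\label{paths}
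If $\Gamma(M)$ is connected, then it does not contain two vertex-disjoint undirected paths, one joining $a$ to $b$ and the other joining $A$ to $B$.
\end{lem}

\begin{proof}
We use three standard facts. Omitting one factor from a product of transpositions multiplies the product by a transposition. The product of the edges of a tree, in any order, is a single cycle on its vertices. Multiplying an $n$-cycle by a transposition cuts its cyclic order into two arcs, which are the cycles of the product.

Suppose that the two paths exist, and extend them to a spanning tree $T$. It omits exactly one edge of $\Gamma(M)$. The product $\pi$ of the edges of $T$, in their original order, is an $n$-cycle, and $f$ differs from $\pi$ by a transposition. By (\ref{cycles}), the cards $a,B,b,A$ occur in $\pi$ in this cyclic order.

Now remove from $T$ an edge which separates the two paths. The product of the remaining edges also differs from $\pi$ by a transposition, and its cycles are the two resulting components. So $\{a,b\}$ and $\{A,B\}$ lie in complementary arcs of $\pi$. This is impossible, since they alternate.
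\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{neg}}]
Consider the five words
\begin{gather*}
\omega_1:=bcagBCA\,,\qquad\omega_2:=bcagACB\,,\qquad\omega_3:=acbgBCA\,,\\
\omega_4:=bcagBAC\,,\qquad\omega_5:=cbagBCA\,.
\end{gather*}
We have $\omega_3=\rho\omega_2$ and $\omega_5=\rho\omega_4$. Lemma \ref{values} shows that $\gamma(\omega_i)=1$ for all five, and that the following six words are null:
\begin{gather}
bacgBCA\,,\qquad bcagCBA\,;\label{null1}\\
bacgACB\,,\qquad bcgaACB\,,\qquad bcagCAB\,,\qquad cagbACB\,.\label{null2}
\end{gather}

Assume that $s_\lambda(\theta_1,\theta_2,\theta_3)=\sum_M\alpha_MM$, where the $M$ are monomials of degree $n$ and all $\alpha_M>0$. From now on, $M$ ranges over those monomials in this sum which take $u_0$ to $v_0$. For every order $\omega$, we have
\begin{equation}\label{sum}
\gamma(\omega)=\sum_{M\text{ compatible with }\omega}\alpha_M\,.
\end{equation}
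Consequently, no $M$ is compatible with a null order.

Let $M$ be compatible with a word. Any two consecutive cards of a block are then joined by an edge of $\Gamma(M)$, for otherwise $M$ would be compatible with the null order obtained by exchanging them. So each block induces a connected subgraph. Let us say that two letters are {\em joined} if some edge connects a card of one to a card of the other. Compatibility is preserved when a letter is moved past letters to which it is not joined.

\underline{Step 1: If $M$ is compatible with $\omega_1$, it is compatible with $\omega_4$ or $\omega_5$.} Since the words (\ref{null1}) are null, $c$ is joined to $a$, and $B$ to $C$. The edge between $c$ and $a$ makes $\Gamma(M)$ connected. If $M$ is compatible with neither $\omega_4$ nor $\omega_5$, then $C$ is also joined to $A$, and $b$ to $c$. We obtain a path from $b$ to $a$ through $c$, and a disjoint path from $B$ to $A$ through the block $C$. This contradicts Lemma \ref{paths}.

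\underline{Step 2: If $M$ is compatible with $\omega_2$, it is compatible with $\omega_4$.} The first three words in (\ref{null2}) show that $c$ is joined to $a$, that $a$ is joined to $g$, and that $A$ is joined to $C$. The fourth shows that $b$ is joined to one of $c,a,g$. Thus $\Gamma(M)$ is connected, and there is a path from $a$ to $b$ within the letters $a,b,c,g$. If $M$ is not compatible with $\omega_4$, then $B$ is joined to $A$ or to $C$. This gives a path from $A$ to $B$ within the letters $A,B,C$, again contradicting Lemma \ref{paths}.

\underline{Step 3: If $M$ is compatible with $\omega_3$, it is compatible with $\omega_5$.} The involution $\rho$ preserves null words and exchanges $\{a,b\}$ with $\{A,B\}$. So the argument of Step 2 applies to the images under $\rho$ of the words used there.

\underline{Step 4: Conclusion.} If $M$ is compatible with $\omega_2$, it has an edge directed from $A$ to $C$, so it is compatible with neither $\omega_1$ nor $\omega_3$. If $M$ is compatible with $\omega_1$, it has an edge directed from $c$ to $a$, so it is not compatible with $\omega_3$. Hence each $M$ is compatible with at most one of $\omega_1,\omega_2,\omega_3$. By (\ref{sum}) and Steps 1--3, we get
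\[3=\gamma(\omega_1)+\gamma(\omega_2)+\gamma(\omega_3)\le\gamma(\omega_4)+\gamma(\omega_5)=2\,,\]
which is absurd.
\end{proof}

\section{Nonnegative two-row evaluations}

The bounds on $k$ and $\lambda_2$ in Theorem \ref{neg} cannot be lowered. The case $\lambda_2\le2$ of the next theorem is contained in \cite{Pos,MPP}.

\begin{thm}\label{pos}
Let $\lambda=(\lambda_1,\lambda_2)$. If $k\le2$ or $\lambda_2\le3$, then $s_\lambda(\theta_1,\ldots,\theta_k)$ lies in $\cE_n^+$ for all $n\ge k$.
\end{thm}

We need some terminology. View a monomial as a multigraph on the index set, with one edge for each factor. All the terms of a defining relation have the same connected components, so $\cE_n$ is a direct sum of subspaces indexed by the set partitions of $[n]$. The {\em connected part} of an element is its component for the partition with one block.

A {\em Pieri word} is a term of some $h_r$ in Theorem \ref{pieri}. It consists of a {\em list} of right indices for each left index, with no right index used twice. The factors in different lists commute. So we may multiply two Pieri words with disjoint sets of right indices by concatenating their lists.

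A {\em tree pair} on a set of indices is a pair $(P,Q)$ of Pieri words such that $PQ$ is a spanning tree of that set. Each right index is then either a {\em double}, which occurs in both $P$ and $Q$, or a {\em leaf}, which occurs in just one of them. We assign a {\em type} to each leaf $\ell$.
\begin{itemize}
\item A leaf in $P$ has type 1 if it is last in its list. It has type 2 if its list ends with $\ell,d$, where $d$ is a double which is first in its list in $Q$.
\item A leaf in $Q$ has type 1 if it is first in its list. It has type 2 if its list begins with $d,\ell$, where $d$ is a double which is last in its list in $P$.
\item All other leaves have type 3.
\end{itemize}

Let $I$ be a set of $t$ left indices, and $J$ a set of $t$ right indices. A tree pair $(P_0,Q_0)$ on $I\cup J$ has $t-1$ doubles and one leaf. If $P',Q'$ are Pieri words which avoid $J$, we can form the pair
\begin{equation}\label{factor}
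(P,Q)=(P'P_0\,,\;Q_0Q')\,.
\end{equation}
Whether this is a tree pair on a given larger set depends only on $(I,J,P',Q')$. If it is, then the leaf of $(P_0,Q_0)$ has the same type in $(P,Q)$ as in $(P_0,Q_0)$. Conversely, a leaf $\ell$ of type $t\le2$ in a tree pair determines a unique factorization (\ref{factor}) with $|I|=|J|=t$ in which $\ell$ is the leaf of $(P_0,Q_0)$. Indeed, we must take $J=\{\ell\}$ or $J=\{\ell,d\}$, and $I$ is the set of neighbors of $J$.

\begin{lem}\label{local}
Let $|I|=|J|=t\le3$. Let $L(I,J)$, respectively $R(I,J)$, be the sum of $P_0Q_0$ over the tree pairs on $I\cup J$ whose leaf has type $t$ and lies in $P_0$, respectively in $Q_0$. Then $L(I,J)=R(I,J)$.
\end{lem}

\begin{proof}
We use induction on $t$. Take the connected part of the identity $h_th_{t-1}=h_{t-1}h_t$ in $\cE_{I\cup J}$. Its left side is the sum over all tree pairs with the leaf in the first word, and its right side is the sum over those with the leaf in the second word. Only types at most $t$ occur. For each $s<t$, the factorization (\ref{factor}) writes the terms of type $s$ on the two sides as $\sum P'L(I',J')Q'$ and $\sum P'R(I',J')Q'$, where both sums range over the same data with $|I'|=|J'|=s$. These sums are equal by induction, so the terms of type $t$ have equal sums too.
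\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{pos}}]
If $k=1$, then $s_\lambda$ is $h_{\lambda_1}$ or $0$. If $k=2$, then $s_\lambda=e_2^{\lambda_2}h_{\lambda_1-\lambda_2}$. Both cases follow from Theorem \ref{pieri}, as $\cE_n^+$ is closed under products. So let $\lambda_2\le3$.

\underline{Step 1: Reduction to connected parts.} Fix a set partition $\{S_1,\ldots,S_r\}$ of $[n]$. The corresponding component of $s_\lambda(\theta_1,\ldots,\theta_k)$ involves only generators with both indices in one block. So in computing it, we may replace each $\theta_i$ by $\theta_i^{S_j}$, where $i\in S_j$. By the Littlewood-Richardson rule, $s_\lambda$ is a nonnegative integer combination of products $s_{\nu^1}\cdots s_{\nu^r}$, where $\nu^j\subseteq\lambda$, and the variables of $s_{\nu^j}$ are indexed by the left indices in $S_j$. Our component is the same combination of the products of the connected parts. It therefore suffices to show that the connected part of $s_\lambda$ lies in $\cE_n^+$, for all $k,n$ and all two-row $\lambda$ with $\lambda_2\le3$. We already know this for $k\le 2$, so let $k\ge3$.

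\underline{Step 2: Reduction to trees.} By (\ref{JT}), there is nothing to prove unless $h_{\lambda_1+1}h_{\lambda_2-1}$ has a connected term. In such a term, the right indices have degree $1$ or $2$, and at most $\lambda_2-1\le2$ of them have degree $2$. At least $k-1$ right indices of degree $2$ are needed to connect the left indices. This forces $k=3$ and $\lambda_2=3$, as well as $n-3=\lambda_1+1$.

All connected terms in (\ref{JT}) now have degree $n-1$, so they come from tree pairs on $[n]$, each with two doubles and $\lambda_1-1\ge2$ leaves. The negative terms are given by the set ${\mathcal L}$ of tree pairs with no leaf in $Q$. The positive terms are given by the set ${\mathcal R}$ of tree pairs with exactly one leaf in $Q$.

\underline{Step 3: Cancellation.} Consider all data $(I,J,P',Q')$ with $|I|=|J|\in\{1,2,3\}$ for which (\ref{factor}) is a tree pair on $[n]$ and $Q'$ contains no leaf. By Lemma \ref{local}, each of them gives an identity
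\begin{equation}\label{group}
P'\,L(I,J)\,Q'=P'\,R(I,J)\,Q'\,,
\end{equation}
whose left side is a sum over a subset of ${\mathcal L}$, and whose right side is a sum over a subset of ${\mathcal R}$.

A pair in ${\mathcal R}$ occurs in at most one of these identities. Indeed, the type of its leaf in $Q$ gives $|J|$, and the data are then determined. For types 1 and 2 this was noted above; for type 3, the set $J$ consists of this leaf and the two doubles.

We claim that each pair $(P,Q)$ in ${\mathcal L}$ occurs in at least one of the identities. This is clear if it has a leaf of type 1 or 2, so assume that all its leaves have type 3. Then no list of $P$ ends with a leaf. Furthermore, no leaf lies between the two doubles in a list of $P$. For if the doubles share a list in $P$, then they lie in different lists of $Q$, as $PQ$ is a tree; each is then first in its list in $Q$, so a leaf immediately before the later one would have type 2. Thus, in every list of $P$, the leaves precede the doubles. Choose a leaf which is immediately followed by a double, and let $P'$ consist of all the other leaves. This gives a factorization (\ref{factor}) with $|I|=|J|=3$ and $Q'=1$, which proves the claim.

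Using all the identities (\ref{group}), we see that the connected part of $s_\lambda$ is the sum of the unused terms of ${\mathcal R}$, plus each term of ${\mathcal L}$ with a coefficient one less than the number of times it is used. This lies in $\cE_n^+$.
\end{proof}

\section{Consequences for the nonnegativity conjectures}

\begin{cor}\label{false}
Conjectures {\rm\ref{conjH}} and {\rm\ref{conjK}} are false for every $n\ge8$. Both fail for the permutation $w=1672345\,8\ldots n$.
\end{cor}

\begin{proof}
We have $\fs_w=s_{(4,4)}(x_1,x_2,x_3)$, so $\fs_w(\theta)\notin\cE_n^+$ by Theorem \ref{neg}. The lowest degree components of $\fg_w$ and $\kappa_p$ are $\fs_w$ and $\theta_p$. Hence the component of degree $l(w)$ in $\fg_w(\kappa)$ is $\fs_w(\theta)$.
\end{proof}

Within the class of Schur polynomials, this counterexample has the smallest possible $n$.

\begin{cor}\label{grass}
Conjecture {\rm\ref{conjH}} holds for all Grassmannian permutations in $S_n$ if and only if $n\le7$.
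\end{cor}

\begin{proof}
Let $n\le7$, and let $\lambda$ fit in the rectangle with $k$ rows and $n-k$ columns. The automorphism $[ij]\mapsto[n+1-j,\,n+1-i]$ preserves $\cE_n^+$, and sends $\theta_p$ to $-\theta_{n+1-p}$. Since the symmetric polynomials without constant term vanish at the Dunkl elements, it sends $s_\lambda(\theta_1,\ldots,\theta_k)$ to $s_{\lambda'}(\theta_1,\ldots,\theta_{n-k})$, where $\lambda'$ is the conjugate partition. So we may assume that $k\le3$.

We use induction on $|\lambda|$. If $\lambda$ has $k$ rows, then $s_\lambda=e_k\,s_\mu$, where $\mu$ is $\lambda$ without its first column. If $\lambda_1=n-k$, then $s_\lambda=h_{n-k}\,s_\mu$, where $\mu$ is $\lambda$ without its first row; this follows from Pieri's rule, because shapes with more than $n-k$ columns evaluate to $0$. In both cases, we conclude by Theorem \ref{pieri} and induction. Otherwise, $\lambda$ has at most two rows, and if it has two, then $k=3$ and $\lambda_2\le n-4\le3$. So Theorem \ref{pos} applies. The converse is Corollary \ref{false}.
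\end{proof}

The failure is not confined to two-row shapes, or to Grassmannian permutations. For $w$ in $S_N$, let $123\times w$ be the permutation $1,2,3,w(1)+3,\ldots,w(N)+3$.

\begin{cor}\label{many}\
\begin{enumerate}
\item Let $\lambda$ be a partition with $r$ nonzero parts such that $\lambda_j-\lambda_{j+1}\ge4$ for some $j\ge2$. If $k\ge r+3$ and $n-k>2\lambda_1$, then $s_\lambda(\theta_1,\ldots,\theta_k)\notin\cE_n^+$.
\item The proportion of permutations $w$ in $S_N$ with $\fs_{123\times w}(\theta)\in\cE_{N+8}^+$ is at most $(719/720)^{\lfloor N/6\rfloor}$.
\end{enumerate}
\end{cor}

\begin{proof}
Let $[n]=S\sqcup T$, and let $\varphi=\sum_v\varphi_v(x_S)\,\fs_v(x_T)$ be a polynomial, with $v$ ranging over $S_{|T|}$. We claim that if $\varphi(\theta)\in\cE_n^+$, then $\varphi_v(\theta^S)\in\cE_S^+$ for each $v$. Apply the homomorphism $\cE_n\to\cE_S\otimes\cE_T$ which kills the generators having one index in each set. Then apply, to the second factor, the functional which takes $y$ to the coefficient of $v$ in $y\cdot{\rm id}$ in the Bruhat representation. This functional is nonnegative on monomials, and its value on $\fs_{v'}(\theta^T)$ is $\chi(v=v')$. The claim follows.

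For (1), take $T=\{4,\ldots,k+\lambda_1\}$, and use the expansion
\[s_\lambda(x_1,\ldots,x_k)=\sum_{\mu\subseteq\lambda}s_{\lambda/\mu}(x_1,x_2,x_3)\,s_\mu(x_4,\ldots,x_k)\,.\]
Choose $\mu$ by replacing both $\lambda_{j-1}$ and $\lambda_j$ with $\lambda_j-4$. Then $\lambda/\mu$ is a translate of the shape $(\lambda_{j-1}-\lambda_j+4,\,4)$. The set $S$ has three left indices and at least $\lambda_1+1\ge\lambda_{j-1}-\lambda_j+5$ right ones, so Theorem \ref{neg} applies.

For (2), take $T=\{4,\ldots,N+3\}$. By \cite{BJS}, we have
\[\fs_w(x)=\sum x_{i_1}\cdots x_{i_{l(w)}}\,,\]
summed over the reduced words $r_1r_2\ldots$ of $w$ and the weakly increasing sequences $i_1,i_2,\ldots$ of positive integers such that $i_m\le r_m$, and such that $i_m<i_{m+1}$ whenever $r_m<r_{m+1}$. Apply this to $123\times w$, and split each sequence after its last entry which is at most $3$. We obtain
\[\fs_{123\times w}=\sum_{w=uv,\ l(w)=l(u)+l(v)}F_u(x_1,x_2,x_3)\,\fs_v(x_4,x_5,\ldots)\,,\]
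where $F_u$ is the Stanley symmetric function, that is, the stable limit of $\fs_u$. Suppose that six consecutive values appear in decreasing order in $w$. Then every permutation of these six values occurs as a factor $u$. This includes a shift of $561234$, for which $F_u=s_{(4,4)}$. As $S$ consists of $1,2,3$ and five larger indices, Theorem \ref{neg} gives $\fs_{123\times w}(\theta)\notin\cE_{N+8}^+$. Finally, $\lfloor N/6\rfloor$ disjoint sets of six consecutive values appear in decreasing order independently, each with probability $1/720$.
\end{proof}

\begin{rem}\
\begin{enumerate}
\item The quantum nonnegativity conjecture \cite[Conjecture 14.1]{FK} specializes to Conjecture \ref{conjH} when the quantum parameters are set to $0$. So it is also false for $n\ge8$.
\item The proof of Theorem \ref{neg} takes place in the extended Bruhat representation. Hence nonnegativity cannot be restored by adding any relations which hold in that representation. We do not know whether $\fs_w(\theta)$ always acts as a nonnegative combination of monomials in the ordinary Bruhat representation. In particular, there is no conflict with the positive rule in \cite{Yu}.
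\item We have not determined the smallest $n$ for which either conjecture fails. By Corollary \ref{grass}, a counterexample to Conjecture \ref{conjH} with $n\le7$ would have to be a permutation with at least two descents.
\end{enumerate}
\end{rem}

\begin{thebibliography}{9}

\bibitem{BJS}
S.~Billey, W.~Jockusch, and R.~P. Stanley.
Some combinatorial properties of Schubert polynomials.
{\em J. Algebraic Combin.}, 2:345--374, 1993.

\bibitem{FGX}
N.~J.~Y. Fan, P.~L. Guo, and R.~Xiong.
Pieri and Murnaghan--Nakayama type rules for Chern classes of Schubert cells.
arXiv:2211.06802.

\bibitem{FK}
S.~Fomin and A.~N. Kirillov.
Quadratic algebras, Dunkl elements, and Schubert calculus.
In {\em Advances in Geometry}, Progr. Math. 172, pages 147--182. Birkh\"auser, Boston, 1999.

\bibitem{KM}
A.~N. Kirillov and T.~Maeno.
On some noncommutative algebras related to $K$-theory of flag varieties, part~I.
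arXiv:math/0504290.

\bibitem{Lee}
S.~J. Lee.
Chern class of Schubert cells in the flag manifold and related algebras.
arXiv:1604.04523.

\bibitem{Len}
C.~Lenart.
The $K$-theory of the flag variety and the Fomin-Kirillov quadratic algebra.
arXiv:math/0402271.

\bibitem{MPP}
K.~M\'esz\'aros, G.~Panova, and A.~Postnikov.
Schur times Schubert via the Fomin-Kirillov algebra.
{\em Electron. J. Combin.}, 21(1), Paper 1.39, 2014.

\bibitem{Pos}
A.~Postnikov.
On a quantum version of Pieri's formula.
In {\em Advances in Geometry}, Progr. Math. 172, pages 371--383. Birkh\"auser, Boston, 1999.

\bibitem{Yu}
T.~Yu.
Two-row Schur times Schubert via parallel classes of positroid varieties.
arXiv:2611.07351.

\end{thebibliography}

\end{document}
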